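\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Lat}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\inter}{int}
\DeclareMathOperator{\lk}{lk}

\begin{document}

\title[Concurrent affine diameters]{The theorem on concurrent affine diameters of convex bodies and its applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In \cite{G} Gr\"unbaum asked whether every convex body in $\R^n$ contains a point lying on $n+1$ affine diameters. We prove that it does, in every dimension and with no regularity assumption. The proof rests on a curvature integral attached to the Wigner caustic of the body. As a corollary we obtain the concurrent normals conjecture for bodies of constant width. We also show that the Wigner caustic of a smooth body has singular points of large corank. It follows that for a generic smooth body the maximal number of concurrent affine diameters grows faster than any power of $n$.
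\end{abstract}

\maketitle

\section{Introduction}

An affine diameter of a convex body is a chord whose endpoints lie in distinct parallel supporting hyperplanes. The midpoints of the affine diameters form the Wigner caustic, and their envelope is the Centre Symmetry Set. In the plane the global geometry of these sets is well understood. For a generic oval each of them has an odd number of cusps, at least three (\cite{B, GH}). W.~Domitrz and M.~Zwierzy\'nski (\cite{DZ}) applied their Gauss-Bonnet formulas to the affine extended wave front, which is the ruled surface formed by the affine diameters.

In higher dimensions the first global question is how many sheets of this front must lie over one point. A.~Kosi\'nski (\cite{K}) proved that every convex body has three concurrent affine diameters. In 1963 B.~Gr\"unbaum (\cite{G}) asked whether in $\R^n$ there are always $n+1$ of them. The positive answer is known as Gr\"unbaum's conjecture (see the survey \cite{S}). It was verified under additional assumptions on measures of symmetry of the body (\cite{GT}), but as far as we know no general bound growing with $n$ has been published. The concurrent normals conjecture is closely related. It predicts an interior point lying on normals from $2n$ boundary points. It was proved by E.~Heil for $n=3$ and by J.~Pardon for $n=4$ and $C^{1,1}$ boundary (\cite{H, P}, see also \cite{GrP}).

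We prove Gr\"unbaum's conjecture (Theorem \ref{ThmMain}). For odd $n$ we get $n+2$ diameters. The affine diameters through a point $x$ are the critical points of an odd function $g_x$ on the sphere. The middle homology of the sublevel sets of $g_x$ forms flat bundles with indefinite forms, whose ranks jump along the Wigner caustic. We glue their Chern forms into one closed form. Its integral vanishes if there are few diameters through each point, and a deformation argument shows that it never vanishes. The use of Chern classes of the positive part of a flat bundle goes back to M.~Atiyah and W.~Meyer (\cite{At, M}). The gluing along isotropic subspaces is modelled on the work of M.~Goresky and W.~Pardon (\cite{GP}).

Section \ref{SecTheorem} relates affine diameters to homology and ends with the main result, Theorem \ref{ThmMain}. Section \ref{SecProof} contains its proof. In Section \ref{SecWidth} we deduce the concurrent normals conjecture for bodies of constant width. In Section \ref{SecWigner} we study singularities of the Wigner caustic and show that a generic smooth body has at least $\exp\big(c(n/\log n)^{1/4}\big)$ concurrent affine diameters (Theorem \ref{ThmGeneric}).

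\section{The theorem on affine diameters}\label{SecTheorem}

Let $K\subset\R^n$, $n\geq3$, be a compact convex set with non-empty interior. Let $h$ be its support function and let $S$ be the unit sphere. For $u\neq0$ let $F(u)=\{a\in K:\langle a,u\rangle=h(u)\}$. Homology has complex coefficients unless stated otherwise.

\begin{defn}
A chord $[a,b]$ is an \emph{affine diameter} of $K$ if the compact set
\[
N(a,b)=\{u\in S: a\in F(u),\ b\in F(-u)\}=-N(b,a)
\]
is non-empty. The \emph{Wigner caustic} of $K$ is the set of midpoints of affine diameters.
\end{defn}

For $x\in\R^n$ we put
\begin{align}\label{EqFamily}
f(u)=\frac{h(u)-h(-u)}2,\quad w(u)=\frac{h(u)+h(-u)}2,\quad g_x(u)=\frac{f(u)-\langle x,u\rangle}{w(u)}.
\end{align}
Then $g_x$ is an odd Lipschitz function on $S$, and $|g_x|<1$ for $x\in\inter K$. If $F(u)=\{a\}$, $F(-u)=\{b\}$ and $t=g_x(u)$, then
\begin{align}\label{EqGrad}
\nabla g_x(u)=\frac1{w(u)}\left(\frac{1-t}2\,a+\frac{1+t}2\,b-x\right).
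\end{align}

\begin{defn}
A point $u\in S$ is \emph{critical} for $g_x$ if $x\in\frac{1-t}2F(u)+\frac{1+t}2F(-u)$, where $t=g_x(u)$.
\end{defn}

For $x\in\inter K$ the critical set is therefore the union of the sets $N(a,b)$ over the ordered diameters $(a,b)$ through $x$.

We call a point \emph{regular} for a Lipschitz function $\varphi$ if, near this point, $\varphi$ increases along some smooth vector field at a rate bounded below by a positive constant. A non-critical point of $g_x$ is regular, with one vector field for all nearby $x$. This follows from \eqref{EqGrad}, the separation theorem and the upper semicontinuity of $F$. Such vector fields can be glued by a partition of unity, so the usual deformation lemma holds.

For a compact set $N\subset\{\varphi=t\}$ the \emph{local group} is
\[
C(\varphi,N)=\varinjlim_{U\supset N}H^*\big(U,U\cap\{\varphi<t\}\big),
\]
where $U$ runs over open neighbourhoods. We use three standard facts (see \cite{KS}, Chapters II and III).

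\begin{enumerate}[(A)]
\item $C(\varphi,N)$ does not change if $N$ is replaced by a compact subset containing all its non-regular points. Indeed, it is the cohomology of $N$ with coefficients in $R\Gamma_{\{\varphi\geq t\}}\mathbb C$, whose stalks vanish at the regular points of $N$.
\item Suppose the manifold is closed and $t$ is the only level in $[t-\eta,t+\eta]$ with non-regular points. Then $H^*(\{\varphi<t+\eta\},\{\varphi<t-\eta\})$ is finite-dimensional and equals $C(\varphi,\{\varphi=t\})$. So the local groups satisfy the Morse inequalities.
\item An inclusion of open subsets of a product of two oriented manifolds is a homology isomorphism if it is one on every fibre. This follows from Poincar\'e duality and the Leray spectral sequence with compact supports.
\end{enumerate}

If $h$ is smooth, the next proposition follows at once from Sard's theorem. For a general body it needs a longer argument.

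\begin{prop}\label{PropCount}
Suppose that every interior point of $K$ lies on at most $k$ affine diameters. Then for all $x$ in a dense subset of $\inter K$
\[
\dim H_j\big(\{g_x<t\},\{g_x<t'\}\big)\leq k-1\qquad(0<j<n-1,\ -\infty\leq t'\leq t).
\]
\end{prop}

\begin{proof}
\emph{Step 1.} Let $[a,b]$ meet $\inter K$, let $u\in N(a,b)$, and let $T_1$, $T_2$ be the direction spaces of $F(u)$, $F(-u)$. We claim that $T_1\cap T_2=0$. Move $a,b$ slightly into the relative interiors of these faces. For small $e\in T_1\cap T_2$ all the diameters $[a+e,b-e]$ have the same midpoint, which lies in $\inter K$. This proves the claim.

Hence the sets $N(a,b)$ of different ordered diameters through an interior point are disjoint. Moreover $a-b$ has only one representation as a difference of points of $K$.

We will show that $\dim C(g_x,N(a,b))\leq1$ for a dense set of $x$ and all $(a,b)$ through $x$. This suffices. Indeed, let $c_j$ be the total dimension of the local groups in degree $j$. By (B), $\sum c_jz^j=1+z^{n-1}+(1+z)Q(z)$, where $Q$ has non-negative coefficients. Since $\sum c_j\leq2k$, we get $c_j\leq Q(1)\leq k-1$ for $0<j<n-1$, and $c_j$ bounds the dimension in the statement.

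\emph{Step 2.} Call $(a,b)$ \emph{essential} at $x$ if its local group is non-zero. Let it be essential at $x_1$, with local group $A$ and level $t_0$. Add to all $g_x$ one $C^1$-small smooth function which vanishes near $N(a,b)$ and is a non-zero constant near the rest of the critical set of $g_{x_1}$. Denote the result by $\hat g_x$.

For small $\eta$ and for $x$ near $x_1$, the critical points of $\hat g_x$ with values in $[t_0-2\eta,t_0+2\eta]$ come from diameters close to $(a,b)$, and their values are close to $t_0$. Comparing nested sublevel sets we get
\[
H^*\big(\{\hat g_x<t_0+\eta\},\{\hat g_x<t_0-\eta\}\big)\cong A.
\]
So some diameter close to $(a,b)$ is essential at $x$.

In a given open subset of $\inter K$ choose $x_1$ with the largest number of essential ordered diameters. Near $x_1$ this number is constant. Therefore each essential $(a,b)$ continues to a unique continuous family $(a(x),b(x))$ of essential diameters, with level $\tau(x)$ and local group $A$. We must show that $\dim A=1$.

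The map $x\mapsto(a(x)-b(x),\tau(x))\in\partial(K-K)\times(-1,1)$ is injective by Step 1, hence open by invariance of domain. Fix $u_0\in N(a,b)$. It follows that for some $x_0$ near $x_1$ the points $a_0=a(x_0)$ and $b_0=b(x_0)$ lie in the relative interiors of $F(u_0)$ and $F(-u_0)$. From now on $\hat g_x$, $t_0$ and $\eta$ refer to $x_0$.

\emph{Step 3.} Write $u_0^\perp=T_1\oplus T_2\oplus T_3$ and put $\Phi(y,u)=\hat g_{x_0+y}(u)$ for $y\in T_3$. Every $u\in N(a_0,b_0)$ is orthogonal to $T_1\oplus T_2$. If $u\neq u_0$, then it is not orthogonal to $T_3$, so $\Phi$ is regular at $(0,u)$ in a $y$-direction. Thus all points of $\{y=0,\ \Phi=t_0\}$ other than $(0,u_0)$ are regular.

For a small open ball $\Delta\subset T_3$ about $0$ put $Y_t=\{\Phi<t\}\subset\Delta\times S$ and $O=\{y\in\Delta:\tau(x_0+y)<t_0\}$. By (A), excision and (C),
\[
C(\Phi,(0,u_0))=\varinjlim_\Delta H^*(Y_{t_0+\eta},Y_{t_0}).
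\]
The set $Y_{t_0-\eta}\cup Y_{t_0}|_O$ is contained in $Y_{t_0}$ and in $Y_{t_0-\eta}\cup Y_{t_0+\eta}|_O$. Since $\tau$ is the only essential level near $t_0$, (C) applies to both inclusions. Again by (C), the pair $(Y_{t_0+\eta},Y_{t_0-\eta})$ may be replaced by the product of $\Delta$ and a pair of sublevel sets of $\hat g_{x_0}$. The K\"unneth formula gives
\begin{align}\label{EqTensor}
C(\Phi,(0,u_0))\cong A\otimes\varinjlim_\Delta H^*(\Delta,O).
\end{align}

\emph{Step 4.} It remains to show that the left side of \eqref{EqTensor} has dimension $1$. The space $(a_0-b_0)^\perp$ is dual to $u_0^\perp$. We use the chart $u=u_0+e$, where $e=(e_1,e_2,e_3)\in(a_0-b_0)^\perp$ and $e_i\in T_i^*$. Near $(0,u_0)$ the inequality $\Phi<t_0$ reads $G(e)<\langle y,e_3\rangle$, where
\[
G(e)=\frac{1-t_0}2\big(h(u)-\langle a_0,u\rangle\big)-\frac{1+t_0}2\big(h(-u)+\langle b_0,u\rangle\big).
\]
The two brackets are convex functions of $e$. Their subdifferentials at $0$ are neighbourhoods of the origin in $T_1$ and in $T_2$, respectively. By the upper semicontinuity of subdifferentials, the following holds near $0$:
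\begin{enumerate}[(i)]
\item the Lipschitz constant of $G$ in $e_3$ tends to $0$ as $e\to0$;
\item $G(e_1,0,0)>0$ for $e_1\neq0$, and $G(0,e_2,0)<0$ for $e_2\neq0$;
\item $G(e_1,e_2,0)$ strictly decreases along the field $(-e_1,e_2)$ away from $0$.
\end{enumerate}
To see (iii), note that $a\in F(u)$ satisfies $\langle a-a_0,e\rangle\geq c|e_1|$ with a fixed $c>0$, and $\langle a-a_0,e_2\rangle=o(|e|)$. The same holds for the second bracket with the indices exchanged.

Let $U=\{|y|<r,\ |e_i|<r_i\}$ with $1\gg r\gg r_3\gg r_2\gg r_1$. Such sets form a neighbourhood basis. The projection along $y$ maps $U\cap\{\Phi<t_0\}$ onto $\{G<r|e_3|\}$ with convex fibres. Inside the box $\{|e_i|<r_i\}$ we have the inclusions
\[
\{G<r|e_3|\}\subset\{G(e_1,e_2,0)<0\}\cup\{e_3\neq0\}\subset\{(e_2,e_3)\neq0\}.
\]
The first is a homology isomorphism by (i) and (C). So is the second, because by (ii) and (iii) each trajectory of $(-e_1,e_2)$ in $\{e_2\neq0\}$ meets $\{G(e_1,e_2,0)<0\}$ in a non-empty final interval.

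Thus the map $(e_2,e_3)$ identifies the cohomology of every pair $(U,U\cap\{\Phi<t_0\})$ with that of $(\R^d,\R^d\setminus0)$, where $d=\dim T_2+\dim T_3$. The limit has dimension $1$, and so $\dim A=1$.
\end{proof}

We can now state the main result.

\begin{thm}\label{ThmMain}
Let $K\subset\R^n$, $n\geq3$, be a convex body. Then some interior point of $K$ lies on at least $2\lceil n/2\rceil+1$ affine diameters, or some boundary point of $K$ is the midpoint of infinitely many affine diameters. In particular, $K$ contains a point lying on at least $n+1$ affine diameters.
\end{thm}

\begin{rem}\label{RemInterior}
The second alternative is impossible if $K$ is strictly convex or has $C^1$ boundary. Indeed, a diameter with midpoint in $\partial K$ lies in a supporting hyperplane, and each of its endpoints has a second supporting hyperplane. For $n=2$ the last assertion of the theorem is contained in \cite{K}.
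\end{rem}

\section{The proof of Theorem \ref{ThmMain}}\label{SecProof}

Throughout this section $p=\lceil n/2\rceil\geq2$. We attach a number $\I$ to a family of odd functions parameterized by $\R^{2p}$. It vanishes if certain homology groups are small (Proposition \ref{PropZero}). It does not vanish for admissible families of the form \eqref{EqFamily} (Proposition \ref{PropNonZero}).

Let $X$ be a closed oriented Riemannian manifold of dimension $2m-1$ with a free orientation-preserving involution $\sigma$. Let $\E$ be a $\sigma$-equivariant flat complex bundle on $X$ with a parallel non-degenerate Hermitian form, such that $H_{m-1}(X;\E)=H_m(X;\E)=0$. The main example is $S^{2p-1}$ with the antipodal map and $\E=\mathbb C$.

For a smooth odd function $g$ on $X$ put $M_t=H_{m-1}(\{g<t\};\E)$. If $t$ is a regular value, then by Alexander duality the linking number
\[
\beta(z,z')=\lk(z,\sigma z')
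\]
is a perfect sesquilinear pairing of $M_t$ with $M_{-t}$. For a regular value $\lambda>0$ it gives a form on $M_{-\lambda}$. This form is Hermitian or skew-Hermitian, depending only on $m$, and in the second case we multiply it by $\sqrt{-1}$. It induces a non-degenerate Hermitian form on
\[
V^\lambda=M_{-\lambda}/\ker(M_{-\lambda}\to M_\lambda).
\]

\begin{defn}
A continuous odd function $\ell$ on $X$ is a \emph{$\lambda$-wall} for $g$ if every ascending gradient trajectory starting in $\{\ell=0,\ |g|\leq\lambda\}$ enters $\{g>\lambda\}$. The function $g$ is \emph{admissible} if some continuous odd function has no zeros on $\{g=0,\ dg=0\}$.
\end{defn}

A $\lambda$-wall remains a wall if $\lambda$ is decreased, or if $g$ and the metric are slightly perturbed. For $0<c\leq1$ and $\lambda<c^2/4$,
\begin{align}\label{EqWall}
\text{if }|g|+|\nabla g|\geq c\text{ within distance }c\text{ of }\{\ell=0\},\text{ then }\ell\text{ is a }\lambda\text{-wall}.
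\end{align}
Indeed, a trajectory staying in $\{|g|\leq\lambda\}$ would gain at least $c^2/2$ before leaving this neighbourhood. So $g$ is admissible if and only if it has a $\lambda$-wall for some $\lambda>0$.

Let $0<\lambda_0\leq\dots\leq\lambda_q$ be regular values of $g$ and let $\ell_i$ be a $\lambda_i$-wall. We define the following subspaces of $V=V^{\lambda_0}$:
\begin{itemize}
\item $P_i$ is the image of $M_{-\lambda_i}$, $D_i$ is the kernel of $V\to M_{\lambda_i}$, and $I_i=P_i\cap D_i$;
\item $D_i^\pm$ consists of the classes of cycles $\partial\gamma$ in $\{g<-\lambda_0\}$, where $\gamma$ is a chain in $\{g<\lambda_i,\ \pm\ell_i>0\}$;
\item $P_i^\pm=P_i+D_i^\pm$.
\end{itemize}
By duality $D_i=P_i^\perp$ and $P_i/I_i=V^{\lambda_i}$, where $\perp$ refers to $\beta$. Let $\Lat$ be the lattice of subspaces generated by all $P_i$, $D_i$, $P_i^\pm$.

\begin{lem}\label{LemLattice}
The images of $D_i^+$ and $D_i^-$ in $D_i/I_i$ are complementary isotropic subspaces. The lattice $\Lat$ is closed under $\perp$, and $V$ has a basis containing a basis of every member of $\Lat$.
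\end{lem}

\begin{proof}
If $\gamma,\gamma'$ lie in $\{\ell_i>0\}$, then $\gamma$ misses $\sigma\partial\gamma'$. So $D_i^+$ is isotropic, and likewise $D_i^-$.

An element of $P_i\cap D_j$ is represented by a cycle $\partial\gamma$ in $\{g<-\lambda_i\}$, where $\gamma$ lies in $\{g<\lambda_j\}$. Push $\gamma$ down by the gradient flow for a long time. By compactness, for each $l\geq\max(i,j)$ the new chain meets $\{\ell_l=0\}$ only in $\{g<-\lambda_l\}$. Subdivide it and discard the simplices lying in $\{g<-\lambda_i\}$. What remains is a sum of chains with boundary in $\{g<-\lambda_i\}$, on each of which all these $\ell_l$ have constant sign. So $P_i\cap D_j$ is spanned by vectors which, for each such $l$, lie in $D_l^+$ or in $D_l^-$. Call these vectors pure.

In particular $D_l=D_l^++D_l^-$. The form on $D_l/I_l$ is non-degenerate, so the first assertion follows. It gives $(P_l^\pm)^\perp=P_l^\pm\cap D_l$, which proves the second.

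Put $P_{q+1}=0$ and $D_{q+1}=V$. In each $P_i\cap D_j$ choose a basis modulo $P_{i+1}\cap D_j+P_i\cap D_{j-1}$, using pure vectors when $j\leq q$. As for any two flags, the union is a basis of $V$ containing bases of all $P_i$ and $D_j$. The vectors with $i<l$ and $j\leq l$ form a basis of $D_l/I_l$, and each lies in $D_l^+$ or $D_l^-$. So the basis also contains bases of $P_l^\pm$.
\end{proof}

\begin{defn}
A \emph{polarization} of $V$ is an involution $J$ preserving $\beta$ such that $\beta(J\cdot,\cdot)$ is positive definite. Let $\pi_A$ be the orthogonal projection onto a subspace $A$ in this inner product. We call $J$ \emph{adapted} if the projections $\pi_A$, $A\in\Lat$, commute.
\end{defn}

We have $J\pi_AJ=1-\pi_{A^\perp}$. So an adapted $J$ preserves the orthogonal complement $P_i\ominus I_i$ of $I_i$ in $P_i$, and it induces a polarization of $V^{\lambda_i}$.

The induced polarization is again adapted. Indeed, for $l>i$ the subspaces $P_l$, $D_l$, $P_l^\pm$ of $V^{\lambda_i}$ are the images of $P_l$, $D_l\cap P_i$, $P_l^\pm\cap P_i$. For $P_l^\pm$ one inclusion is clear. The other follows from Lemma \ref{LemLattice} for $V^{\lambda_i}$, because $D_l^\pm\cap P_i$ is isotropic.

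\begin{lem}\label{LemContractible}
The adapted polarizations form a non-empty contractible manifold.
\end{lem}

\begin{proof}
A \emph{splitting} is a decomposition $V=\bigoplus V_\alpha$, indexed by subsets $\alpha\subset\Lat$, such that $A=\bigoplus_{\alpha\ni A}V_\alpha$ for all $A\in\Lat$. Splittings exist by Lemma \ref{LemLattice}. The unipotent radical $\mathcal U$ of the group of automorphisms preserving all members of $\Lat$ acts simply transitively on them.

Taking the $\beta$-dual decomposition is an involution on splittings, with $\alpha^*=\{A^\perp:A\notin\alpha\}$ on indices. It is compatible with the involution $\theta$ of $\mathcal U$ given by the inverse of the $\beta$-adjoint. If the dual of a splitting $s$ is $us$, then $\theta(u)=u^{-1}$, and $u^{1/2}s$ is self-dual. The self-dual splittings form one free orbit of $\mathcal U^\theta$, which is diffeomorphic to a vector space.

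Taking joint eigenspaces of the $\pi_A$, we see that an adapted polarization is the same as a self-dual splitting together with a polarization satisfying $JV_\alpha=V_{\alpha^*}$. The latter amounts to an inner product on $V_\alpha$ for each pair $\alpha\neq\alpha^*$ and a polarization of $V_\alpha$ for each $\alpha=\alpha^*$. These choices form contractible symmetric spaces.
\end{proof}

Let $Z=\R^{2p}$ or $Z=\R^{2p}\times[0,1]$. A smooth family $(g_x)_{x\in Z}$ is \emph{admissible} if every $g_x$ is admissible and, for $x$ outside a compact set, $g_x$ has no critical values in $[-1,1]$ and $M_0=0$. The metric may depend on $x$.

Choose a finite open cover $\{U_i\}$ of $Z$, numbers $0<\lambda_1\leq\lambda_2\leq\dots<1$ and functions $\ell_i$, such that $\lambda_i$ is a regular value and $\ell_i$ is a $\lambda_i$-wall for all $g_x$, $x\in U_i$. The spaces $V^{\lambda_i}$ form a flat Hermitian bundle $V_i$ over $U_i$.

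For $j>i$ the subspaces $P_j,D_j,P_j^\pm\subset V_i$ form flat subbundles over $U_i\cap U_j$. For $P_j^\pm$ this holds because a representing chain $\gamma$ serves for all nearby $x$, and $\dim P_j^\pm$ is locally constant by Lemma \ref{LemLattice}.

Choose smooth functions $\rho_i:Z\to[0,1]$ with supports $Z_i\subset U_i$, such that the interiors $O_i$ of the sets $\{\rho_i=1\}$ cover $Z$. We need polarizations $J_i$ of $V_i$ near $Z_i$ with the following property. For every set $\Lambda$ of indices, near $Z_\Lambda=\bigcap_{j\in\Lambda}Z_j$ the polarization $J_{\min\Lambda}$ is adapted to the lattice given by $\Lambda$ and induces the other $J_j$, $j\in\Lambda$.

We construct them near the sets $Z_\Lambda$ by descending induction on $|\Lambda|$. At each step the polarization is already prescribed, consistently, near the closed set $\bigcup_{\Lambda'\supsetneq\Lambda}Z_{\Lambda'}$. It extends by Lemma \ref{LemContractible}.

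Now fix $i$. Write $J=J_i$ and let $\nabla$ be the flat connection of $V_i$. Near a point $x\in Z_i$, for the indices $j>i$ with $x\in Z_j$, put
\[
W_j=\pi_{P_j}+\pi_{D_j}-1,\qquad t_j=1-\rho_j.
\]
The operators $W_j$ commute with each other and anticommute with $J$. The eigenvalues $1,0,-1$ of $W_j$ grade the flat flag $I_j\subset I_j^\perp\subset V_i$. Hence $\nabla=\sum_\kappa\nabla_\kappa$, where $\nabla_\kappa$ raises the eigenvalue of each $W_j$ by $\kappa_j\in\{0,1,2\}$. Here $\nabla_0$ is a connection and the other terms are $1$-forms. Put
\begin{align}\label{EqForms}
\nabla^t=\sum_\kappa\Big(\prod_jt_j^{\kappa_j}\Big)\nabla_\kappa,\qquad\widehat\nabla=\tfrac12\big(\nabla^t+J\nabla^tJ\big),\qquad\Omega_r=\tr(JR^r),
\end{align}
where $R$ is the curvature of $\widehat\nabla$ and $r\geq1$. Since $t_j=1$ outside $Z_j$, these objects are smooth on $O_i$. The forms $\Omega_r$ are closed, because $J$ is $\widehat\nabla$-parallel.

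\begin{lem}\label{LemGlue}
The forms $\Omega_r$ agree on the intersections $O_i\cap O_j$. Moreover $\tr R^r=0$.
\end{lem}

\begin{proof}
Let $j>i$. On $O_i\cap O_j$ we have $t_j=0$ and an orthogonal decomposition
\[
V_i=(P_j\ominus I_j)\oplus I_j\oplus JI_j\oplus L^+\oplus L^-,\qquad L^\pm=P_j^\pm\ominus P_j.
\]
The part of $\nabla$ with $\kappa_j=0$ is the graded connection of the flag $I_j\subset I_j^\perp$, so it preserves all five summands. So does $\nabla^t$, because all the projections commute.

On $P_j\ominus I_j\cong V_j$ the operators $W_l$ vanish for $l\leq j$, and for $l>j$ they are those of $V_j$. So this summand contributes the form $\Omega_r$ of $V_j$. The subbundles $I_j\oplus L^+$ and $JI_j\oplus L^-$ are interchanged by $J$, hence both are $\widehat\nabla$-parallel. On their sum $JR^r$ is off-diagonal and has trace zero.

For the second assertion treat the $t_j$ as independent variables. If they are positive, put $T=\prod t_j^{W_j}$. Then $\nabla^t=T\nabla T^{-1}+\sum W_j\,dt_j/t_j$, and the last term cancels in $\widehat\nabla$. So $\widehat\nabla$ is the mean of two flat connections. If $\omega$ is their difference, then $R=-\frac14\omega\wedge\omega$, and $\tr\omega^{2r}=0$. The case $t_j\geq0$ follows by continuity.
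\end{proof}

Thus $\Omega_r$ is a closed compactly supported form on $Z$. For $Z=\R^{2p}$ we put
\[
\I(g)=\int_{\R^{2p}}\Omega_p.
\]
This number does not depend on the choices, and it is invariant under admissible homotopies. Indeed, make the homotopy constant near its ends. Any choices at the two ends then extend over $\R^{2p}\times[0,1]$ by the construction above, and Stokes' theorem applies.

\begin{prop}\label{PropZero}
Let $(g_x)_{x\in\R^{2p}}$ be admissible. Suppose that every $g_x$ has a regular value $\lambda\in(0,1)$ with a $\lambda$-wall and with $\dim V^\lambda<2p$. Then $\I(g)=0$.
\end{prop}

\begin{proof}
Choose the cover so that all $V_i$ have rank less than $2p$. By Lemma \ref{LemLattice} their signatures agree on overlaps. They vanish near infinity, hence everywhere. So the bundles $V_i^+=\ker(J_i-1)$ have rank less than $p$.

By Lemma \ref{LemGlue}, $\tr(R^r|_{V_i^+})=\frac12\Omega_r$. The $p$-th Chern form of $V_i^+$ vanishes. So Newton's identities express $\Omega_p$ as a universal polynomial in $\Omega_1,\dots,\Omega_{p-1}$, in which every monomial has at least two factors. On $\R^{2p}$ one factor is exact and the product of the others is closed and compactly supported. Thus every monomial has integral zero.
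\end{proof}

\begin{prop}\label{PropNonZero}
Let $X\subset\R^{2p}$ be the radial graph of a smooth positive even function on the sphere, and let $f$ be a smooth odd function on $X$. If all the functions $g_x(v)=f(v)-\langle x,v\rangle$ are admissible, then $\I(g)\neq0$.
\end{prop}

\begin{proof}
Multiplying $g_x$ by a positive even function does not change the critical points on the zero level. So after an admissible homotopy $X=S^{2p-1}$. We extend $f$ to be homogeneous of degree $1$.

\emph{Step 1.} On a closed surface of genus $2$ take the flat bundle given by a Fuchsian representation lifted to $SU(1,1)$. Its homology lies in degree $1$. Its positive and negative line subbundles have opposite degrees $\pm1$. Let $B$ be the product of $p$ such surfaces and let $\E$ be the exterior tensor product of these bundles.

Then $H_*(B;\E)$ lies in degree $p$. For a polarization $J_\E$ of $\E$ let $R_\E$ be the curvature of $\frac12(\nabla+J_\E\nabla J_\E)$. We have
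\begin{align}\label{EqB}
\int_B\tr(J_\E R_\E^p)\neq0.
\end{align}
Indeed, the integral does not depend on $J_\E$, and for the product polarization it is $p!$ times the product of the integrals over the surfaces.

Inside a coordinate ball of $B$ choose a non-empty compact codimension zero submanifold $B_-$ with $\chi(B_-)=\frac12\chi(B)$, and put $\Gamma=\partial B_-$. Reglue $TB$ along $\Gamma$ by the reflection in $T\Gamma$. The new bundle is stably isomorphic to $TB$, hence stably trivial. Its Euler number is $\chi(B)-2\chi(B_-)=0$, so it is trivial.

Eliashberg's folding theorem (\cite{E}) states that, for a closed connected manifold of dimension at least $2$ and a non-empty $\Gamma$, this triviality implies the existence of a smooth map $c:B\to\R^{2p}$ which is a local diffeomorphism off $\Gamma$ and has folds along $\Gamma$. We fix such a map, and we choose $J_\E$ parallel on a ball containing $\Gamma$.

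\emph{Step 2.} On $S^{2p-1}\times B$, with $\sigma(u,y)=(-u,y)$ and coefficients in $\E$, consider
\[
G_{x,s}(u,y)=(1-s)f(u)+\langle s\,c(y)-x,u\rangle,\qquad0\leq s\leq1.
\]
Here $m=2p$. Since $p\geq2$, the homology of $S^{2p-1}\times B$ vanishes in degrees $m-1$ and $m$. For large $|x|$ there are no critical values in $[-1,1]$, and $M_0=H_{2p-1}(B;\E)=0$.

The functions $G_{x,0}$ are admissible. For $s>0$ a critical point on the zero level satisfies
\begin{align}\label{EqCrit}
y\in\Gamma,\qquad u\perp dc(T_yB),\qquad x=(1-s)\nabla f(u)+s\,c(y).
\end{align}
If only finitely many $u$ occur for a given $(x,s)$, then a generic linear function of $u$ shows that $G_{x,s}$ is admissible. This is the case for $s=1$.

For $0<s<1$ we achieve it by adding to $f|_{S^{2p-1}}$ a small odd polynomial, which does not change $\I(g)$. Let $\mathcal P$ be a finite-dimensional space of odd polynomials realizing all $1$-jets at any $2p+2$ pairwise non-parallel unit vectors. Consider the tuples formed by a polynomial, a pair $(x,s)$ and $2p+2$ solutions of \eqref{EqCrit} with pairwise non-parallel $u$. They form a manifold of dimension
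\[
\dim\mathcal P+(2p+1)+(2p+2)(2p-1)-(2p+2)2p=\dim\mathcal P-1.
\]
So almost every polynomial is suitable, and $\I(G_{\cdot,0})=\I(G_{\cdot,1})$.

For $s=0$ the sublevel sets are products. The spaces $V^\lambda$, their forms and their lattices are those of $g_x$ tensored with $H=H_p(B;\E)$, carrying its intersection form. Take a constant polarization $J_H$ and use $J_i\otimes J_H$. This gives
\[
\I(G_{\cdot,0})=\tr(J_H)\,\I(g).
\]

\emph{Step 3.} It remains to show that $\I(G_{\cdot,1})\neq0$. We take all $\lambda_i$ small. For a small regular value $\lambda$ let $B_\lambda=\{y:|c(y)-x|\leq\lambda\}$. A component $T$ of $B_\lambda$ is of one of two kinds. Either it is a \emph{sheet}, mapped diffeomorphically onto the ball with degree $\deg T=\pm1$, or it is folded along $\Gamma$ and $\deg T=0$.

The set $\{G_{x,1}<-\lambda\}$ is a disc bundle over $B\setminus B_\lambda$. Hence
\[
M_{-\lambda}\cong H_{2p}(B,B\setminus B_\lambda;\E)=\bigoplus_T\E_T,
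\]
where $\E_T$ is the space of parallel sections over $T$. A section $e\in\E_T$ corresponds to $z_T\otimes e$. Here $z_T$ is the graph of $u=(x-c(y))/|x-c(y)|$ over the boundary of a slightly enlarged $T$.

In $M_\lambda$ the cycle $z_T$ is homologous, up to a universal sign, to $\deg T$ times a fibre $S^{2p-1}\times\{y\}$ with $y\in\inter T$. Since $H_0(B;\E)=0$, we can write $y\otimes e=\partial\gamma$ in $B$. Intersecting $S^{2p-1}\times\gamma$ with $\sigma z_{T'}$ we get
\[
\beta(z_T\otimes e,z_{T'}\otimes e')=\pm\,\delta_{TT'}\deg T\,\langle e,e'\rangle_\E
\]
with a universal sign, which we may ignore. So $V^\lambda$ is the orthogonal sum of the spaces $\E_T$ over the sheets, with the forms multiplied by $\deg T$.

When $\lambda$ increases to $\lambda_j$, some sheets merge in pairs across $\Gamma$. Then $D_j=I_j$ is the sum of the diagonals of these pairs, and $P_j^\pm=P_j=I_j^\perp$. Therefore the polarizations $\bigoplus\deg T\cdot J_\E(y_T)$, where $y_T\in T$ and $c(y_T)=x$, are adapted and induce one another.

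Merging pairs and folded components lie in the ball where $J_\E$ is parallel. There the integrand of \eqref{EqB} vanishes, and on a merging pair $\widehat\nabla$ is flat. On all other sheets $W_j=0$. So $\Omega_p$ is the sum, over the local inverses of $c$ and with their orientation signs, of the pull-backs of $\tr(J_\E R_\E^p)$. Its integral is \eqref{EqB}, which is not zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmMain}]
Suppose that both alternatives fail. Then every interior point lies on at most $2p$ affine diameters, and every point is the midpoint of finitely many.

\emph{Step 1: smoothing.} Let $K'\subset\inter K$ be a body with smooth boundary of positive curvature, close to $K$. Define $f'$, $w'$, $g'_x$ for $K'$ by \eqref{EqFamily}.

Let $x\notin K'$. By \eqref{EqGrad} all critical values of $g'_x$ satisfy $|t|>1$. A critical point with $t<-1$ is the outer normal at $x$ to the body with support function $f'-tw'$. These bodies are strictly nested and positively curved. So $g'_x$ has exactly two critical points, both non-degenerate.

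We claim that there is $\mu\in(0,1)$ such that, for all $K'$ close enough to $K$, every $g'_x$ has a $\mu$-wall. For $x\notin K$ this is clear. Let $x_0\in K$. The critical set of $g_{x_0}$ on the zero level is the union of the sets $N(a,b)$ over the finitely many ordered diameters with midpoint $x_0$. These sets are disjoint, since otherwise convex combinations would give infinitely many such diameters. So some continuous odd function $\ell$ has no zeros on their union.

By \eqref{EqGrad} and a passage to the limit, the hypothesis of \eqref{EqWall} holds for $g'_x$ and $\ell$, with one constant $c$ for all $(x,K')$ near $(x_0,K)$. The claim follows from the compactness of $K$.

Fix $K'$ such that also $|g'_x-g_x|<\mu/20$ for $x\in K$. Let $x\in\R^n$, $\delta\geq\mu/10$ and $-\infty\leq t'\leq t$. Then the map
\begin{align}\label{EqRank}
H_{p-1}\big(\{g'_x<t-\delta\},\{g'_x<t'-\delta\}\big)\to H_{p-1}\big(\{g'_x<t+\delta\},\{g'_x<t'+\delta\}\big)
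\end{align}
has rank less than $2p$. Indeed, $0<p-1<n-1$, so for $x\notin K'$ both groups vanish. For $x\in K'$ the map factors through $H_{p-1}(\{g_{x_1}<t\},\{g_{x_1}<t'\})$, where $x_1$ is a nearby point of the dense set of Proposition \ref{PropCount}.

\emph{Step 2: $n=2p$.} For each $x$ take a regular value $\lambda\in(\mu/10,\mu)$ of $g'_x$. By \eqref{EqRank} with $t=0$, $t'=-\infty$ and $\delta=\lambda$ we have $\dim V^\lambda<2p$. So $\I(g')=0$ by Proposition \ref{PropZero}. This contradicts Proposition \ref{PropNonZero} for $X=\{w'=1\}$.

\emph{Step 3: $n=2p-1$.} Let $X_0=\{w'=1\}$, with the metric transferred radially from $S$. It is a convex hypersurface of positive curvature, and on it $g'_x(v)=f'(v)-\langle x,v\rangle$.

Let $X\subset\R^n\times\R$ be a smooth closed centrally symmetric convex hypersurface whose part in $\{|y|\leq2\}$ is $X_0\times[-2,2]$. Give it a metric which is the product metric on this part. Let $0\leq\chi\leq1$ be an even cut-off function, equal to $1$ on $[-1,1]$ and supported in $(-2,2)$. Put
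\[
G_{x,\xi}(v,y)=\psi(y)+\eps\big(\chi(y)f'(v)-\langle x,v\rangle\big),\qquad\psi(y)=y^3-\xi y.
\]
This family has the form required in Proposition \ref{PropNonZero}, with parameter $(\eps x,\xi)\in\R^{2p}$. We get a contradiction by checking the hypothesis of Proposition \ref{PropZero} for small $\eps$.

Choose $r$ so that for $|x|\geq r$ and $0\leq s\leq1$ the function $sf'-\langle x,\cdot\rangle$ has exactly two critical points on $X_0$, both non-degenerate. There are three cases.

(a) Let $|x|\geq r$. There are no critical points with $G=0$ and $y=0$, so $y$ is a $\lambda$-wall for small regular $\lambda$. Each horizontal section of $\{G\leq-\lambda\}$ is empty, contractible or an $(n-1)$-sphere. The Vietoris-Begle theorem for the projection to the $y$-axis gives $M_{-\lambda}=0$.

(b) Let $|x|\leq r$ and $|\xi|\geq\frac14$. Then $|\psi|+|\psi'|$ has a uniform positive lower bound on $[-2,2]$. So for small $\eps$ and small regular $\lambda$ the function $y$ is a $\lambda$-wall, and the level $-\lambda$ stays regular as $\chi$ is scaled to $0$. After this scaling the sections are as in (a). Again $M_{-\lambda}=0$.

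(c) Let $|x|\leq r$ and $|\xi|\leq\frac14$. For $|y|\geq1$ we have $|G|>\frac12$, and $G$ has the sign of $y$. For $|y|\leq1$ we have $G=\psi(y)+\eps g'_x(v)$, so the gradient flow is a product. Put
\[
y_0=\sqrt{\max(\xi,0)/3},\qquad\eps\tau=\psi(-y_0)=-\psi(y_0).
\]

First we find an $(\eps\mu/5)$-wall. If $\tau\geq\mu/2$, then $y$ is one. Indeed, a trajectory starting in $\{y=0,\ |G|\leq\eps\mu/5\}$ has $\lim G\geq\eps(\tau-\mu/5)>\eps\mu/5$.

If $\tau\leq\mu/2$, take $\chi(y)\ell(v)$, where $\ell$ is a $\mu$-wall for $g'_x$. Suppose that a trajectory starting in $\{\ell=0\}$ stays in $\{|G|\leq\eps\mu/5\}$. Then $y\to\pm y_0$. So at the start $\psi\leq\eps\tau$ and $g'_x\geq-\tau-\mu/5>-\mu$. Hence $g'_x$ eventually exceeds $\mu$, and $\lim G>\eps(\mu-\tau)>\eps\mu/5$. This is a contradiction.

Now let $|t|\leq1$. The part of $\{G<\eps t\}$ with $y\leq-y_0$ is contractible. The part with $y\geq-y_0$ retracts onto $\{g'_x<t+\tau\}\times\{y_0\}$. They meet in $\{g'_x<t-\tau\}\times\{-y_0\}$. So, naturally in $t$,
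\[
M_{\eps t}\cong H_{p-1}\big(\{g'_x<t+\tau\},\{g'_x<t-\tau\}\big).
\]
For a regular value $\lambda=\eps\delta$ with $\mu/10<\delta<\mu/5$, the bound on \eqref{EqRank} gives $\dim V^\lambda<2p$. This completes the proof.
\end{proof}

\section{Applications of the theorem to bodies of constant width}\label{SecWidth}

Theorem \ref{ThmMain} gives the concurrent normals conjecture for bodies of constant width in every dimension, with a larger bound.

\begin{cor}\label{CorWidth}
Every body of constant width in $\R^n$, $n\geq3$, has an interior point lying on normals from at least $4\lceil n/2\rceil+2\geq2n+2$ different boundary points.
\end{cor}

\begin{proof}
Such a body is strictly convex, so Remark \ref{RemInterior} applies. Each of its affine diameters is normal to the boundary at both ends. Different chords through an interior point have different endpoints.
\end{proof}

The same holds for projective hedgehogs, which are the fronts with odd support function (see \cite{MM}).

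\begin{cor}
For every odd $C^2$ function $f$ on $S^{n-1}$, $n\geq3$, there is $x\in\R^n$ such that $f-\langle x,\cdot\rangle$ has at least $4\lceil n/2\rceil+2$ critical points.
\end{cor}

\begin{proof}
Apply Corollary \ref{CorWidth} to the body with support function $C+f$, where $C$ is a large constant.
\end{proof}

\section{Geometry of the Wigner caustic}\label{SecWigner}

Let $\mathcal K^n$ be the space of convex bodies in $\R^n$ with smooth boundary of positive curvature, with the $C^\infty$ topology on support functions. The Wigner caustic of $K\in\mathcal K^n$ is parameterized by $\nabla f:S\to\R^n$. In the plane this map always has singular points. In high dimensions it has very degenerate ones.

\begin{thm}\label{ThmCorank}
Let $q$ be a positive integer with $q^2\log_2(2n)<n/2$. For every $K\in\mathcal K^n$ the map $\nabla f:S\to\R^n$ has a point of corank at least $q-1$.
\end{thm}

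\begin{proof}
The $n\times n$ matrix $A(u)=D^2f(u)$ is odd in $u$, and $A(u)u=0$. So it suffices to show that $A(S)$ meets the variety $Y$ of complex $n\times n$ matrices with kernel of dimension at least $q$. This variety is irreducible of codimension $q^2$. By B\'ezout's theorem its degree $d$ is at most $n^{q^2}$.

By \cite{BRW} the coordinate ring of $Y$ has a graded Ulrich module of rank one. This means that the module has a linear free resolution over the polynomial ring, with ranks $b_i$ satisfying $\sum(-1)^ib_it^i=d(1-t)^{q^2}$. At a matrix outside $Y$ the resolution specializes to an exact sequence of vector spaces.

Suppose that $A(S)$ misses $Y$. Let $L$ be the complexified tautological bundle on $\R P^{n-1}$. Substituting $A(u)$ gives an exact sequence of the bundles $(L^{\otimes i})^{\oplus b_i}$. So in complex $K$-theory
\[
0=d(1-L)^{q^2}=2^{q^2-1}d\,(1-L).
\]
The order of $1-L$ is $2^{\lfloor(n-1)/2\rfloor}$ (\cite{A}). Hence $(2n)^{q^2}\geq2^{q^2}d\geq2^{n/2}$, contrary to the assumption.
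\end{proof}

It follows that generic smooth bodies of large dimension exceed Gr\"unbaum's bound by far.

\begin{thm}\label{ThmGeneric}
Let $q$ be as in Theorem \ref{ThmCorank}, and let $s$ be a positive integer with $s(s+1)/2\leq q-2$. Every body in an open dense subset of $\mathcal K^n$ has a non-empty open set of points lying on at least $2^s$ affine diameters. The same holds within the bodies of constant width. For large $n$ one can take $s\geq c(n/\log n)^{1/4}$ with an absolute constant $c>0$.
\end{thm}

\begin{proof}
It is an open condition that $g_x$ has $2^s$ antipodal pairs of non-degenerate critical points for some $x\in\inter K$. We prove that it is dense. Adding $w\varphi$ to $h$, with $\varphi$ small and odd, adds $\varphi$ to every $g_x$ and does not change the width. So we may perturb $g_x$ freely near one point.

Let $u_0$ be given by Theorem \ref{ThmCorank} and let $x=\nabla f(u_0)$. Then $u_0$ is a critical point of $g_x$, and the kernel $E$ of its Hessian has dimension $e\geq q-1$. Let $C$ be the third differential of $g_x$ on $E$. We find an $s$-dimensional subspace on which $C$ vanishes by a Borsuk-Ulam argument (compare \cite{DK}).

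The functions $C(v_i,v_j,v_l)$, $i\leq j\leq l$, and $\langle v_i,v_j\rangle$, $i<j$, of unit vectors $v_1,\dots,v_s\in E$ form a section of a sum of line bundles over $(\R P^{e-1})^s$. Its top Stiefel-Whitney class is
\[
\prod_{i<j<l}(a_i+a_j+a_l)\prod_{i<j}(a_i+a_j)\prod_ia_i^s\in\mathbb Z_2[a_1,\dots,a_s]/(a_1^e,\dots,a_s^e).
\]
This non-zero polynomial has degree $s(s+1)/2<e$ in each variable, so the class is non-zero. A zero of the section spans the required subspace $E'$.

Add a small quadratic form so that the kernel of the Hessian becomes $E'$. By the splitting lemma, in suitable coordinates the function is $Q(y)+\psi(z)$, where $Q$ is non-degenerate, $z\in\R^s$ and $\psi(z)=O(|z|^4)$. Now add $\delta\sum_i(z_i^3-3\tau^2z_i)$ near $u_0$, with $0<\tau\ll\delta\ll1$. After the substitution $z=\tau\zeta$ and division by $\delta\tau^3$, the part depending on $z$ is $C^2$-close on $\{|\zeta_i|\leq2\}$ to $\sum_i(\zeta_i^3-3\zeta_i)$. So there are $2^s$ non-degenerate critical points near $u_0$. They give $2^s$ different affine diameters through $x$ and through every nearby point.
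\end{proof}

\begin{rem}
Theorem \ref{ThmGeneric} does not imply Theorem \ref{ThmMain} by approximation, because diameters may merge in the limit. We do not know whether the linear order of the bound in Theorem \ref{ThmMain} is optimal for arbitrary convex bodies.
\end{rem}

\end{document}
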